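\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,esint}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Sin}{\Sigma_{\rm in}}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}

\begin{document}

\title[Boundary regularity for the non-cutoff Boltzmann equation]{Sharp boundary regularity for the Boltzmann equation without angular cutoff}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
\textsc{Abstract.} We determine how much of the smoothing effect of the spatially inhomogeneous non-cutoff Boltzmann equation survives at a wall, for in-flow and diffuse boundary conditions. Bounded solutions with controlled mass and energy densities are H\"older continuous up to the boundary if the angular singularity has order $2s\geq 1$, or if the domain is convex. In all other cases, smooth data can create a discontinuity. At an absorbing wall we compute the exact exponent, and show that no solution is differentiable at any grazing point.

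\section{Introduction}

This article is concerned with the Boltzmann equation
\begin{equation}\label{bol}
\partial_tf+v\cdot\nabla_xf=Q(f,f),\qquad 0<t<T,\ x\in\Omega,\ v\in\rr^3,
\end{equation}
in a bounded connected open set $\Omega\subset\rr^3$ with smooth boundary. The collision operator is
$$Q(F,u)=\int_{\rr^3}\int_{S^2}|v-v_*|^\gamma b(\cos\theta)\big(F(v_*')u(v')-F(v_*)u(v)\big)\,d\sigma\,dv_*,$$
where $v',v'_*=\frac12(v+v_*)\pm\frac12|v-v_*|\sigma$ and $\theta$ is the angle between $\sigma$ and $v-v_*$. We assume that
$$0<s<1,\qquad \gamma\leq1,\qquad 0\leq\gamma+2s<2,$$
and that $\theta^{2+2s}(b(\cos\theta)+b(-\cos\theta))$ lies between two positive constants on $(0,\pi/2]$ and has a limit $K$ as $\theta\to0$. Only this sum enters $Q(f,f)$. As in \cite{IS1}, we split it so that $b\approx\theta^{-2-2s}$ on $(0,\pi/2]$ and $b\approx(\pi-\theta)^{\gamma+2s+1}$ on $(\pi/2,\pi)$.

Lerner, Morimoto and Pravda-Starov \cite{LMP} sought the exact relation between the angular singularity and the regularity of solutions. For a linear model in the whole space, they obtained the optimal gain of $2s/(2s+1)$ derivatives in $(t,x)$. For the nonlinear equation with periodic conditions, Imbert and Silvestre \cite{IS2} proved $C^\infty$ estimates under bounds on the mass, energy and entropy densities. They asked whether these estimates hold up to the boundary of a smooth domain with physical boundary conditions \cite[Section 1.2]{IS2}. We answer this question for in-flow and diffuse reflection. The estimates fail, and the regularity that remains depends on both $s$ and the curvature of the wall.

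Let $d$ be a smooth function equal to the signed distance near $\partial\Omega$, with $0<d\leq{\rm dist}(\cdot,\partial\Omega)$ in $\Omega$. Set
$$N(x)=\nabla d(x),\qquad p=v\cdot N(x),\qquad \kappa(x,v)=D^2d(x)(v,v).$$
The set $\partial\Omega\times\rr^3$ splits into the incoming part $\Sin=\{p>0\}$, the outgoing part $\{p<0\}$ and the grazing set $\Sigma_0=\{p=0\}$. A point $z=(t,x,v)$ with $0<t<T$ and $(x,v)\in\Sigma_0$ is called a \emph{grazing point}. Recall that $\Omega$ is convex if and only if $\kappa\leq0$ on $\Sigma_0$. The boundary condition is $f=g$ on $\Sin$. Either $g\geq0$ is prescribed (\emph{in-flow}), or
$$g=\sqrt{2\pi}\,M(v)\int_{\rr^3}f(t,x,w)\,(w\cdot N(x))_-\,dw,\qquad M(v)=(2\pi)^{-\frac32}e^{-\frac{|v|^2}2}$$
(\emph{diffuse reflection}). By a \emph{solution} we mean a distributional solution of \eqref{bol} which belongs to $L^2((0,T)\times\Omega;H^s(B_R))$ for all $R$ and satisfies almost everywhere
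\begin{equation}\label{H}
0\leq f\leq A_0,\qquad \int f\,dv\geq m_0>0,\qquad \int(1+|v|^2)f\,dv\leq E_0.
\end{equation}
Such functions have traces (Section \ref{traces}). Ouyang and Silvestre \cite{OS} bound $\|f(t)\|_{L^\infty}$ for $t>0$ in terms of the macroscopic densities and the boundary data. For positive times, \eqref{H} thus amounts to the hypothesis of \cite{IS2}.

\begin{theorem}\label{T1}
Let $f$ be a solution with diffuse reflection, or with bounded H\"older continuous in-flow data $g$. Let $\tau_0>0$ and $R>0$.

\emph{(i)} The function $f$ is locally H\"older continuous on $(0,T)\times((\overline\Omega\times\rr^3)\setminus\Sigma_0)$. For $a<2$, the map $(t,x)\mapsto f(t,x,\cdot)$ is H\"older continuous from $[\tau_0,T)\times\overline\Omega$ into $L^1(\langle v\rangle^adv)$.

\emph{(ii)} If $s\geq1/2$ or $\Omega$ is convex, then $f$ is H\"older continuous on $[\tau_0,T)\times\overline\Omega\times B_R$.

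\emph{(iii)} Suppose that $s>1/2$ or $\Omega$ is convex, and that the in-flow data extend to a function $g\in C_b^2$. Then, for every $\alpha<s/(1+s)$ and every grazing point $z_0$ with $t_0\geq\tau_0$, $|v_0|\leq R$,
$$|f(z)-g(z_0)|\leq C\big(|t-t_0|^{\frac1{2s}}+|x-x_0-(t-t_0)v_0|^{\frac1{1+2s}}+|v-v_0|\big)^\alpha.$$

The constants and the unspecified exponents depend only on $\Omega$, the kernel, $A_0,m_0,E_0$, the norm of the in-flow data, and $\tau_0,R,a,\alpha$.
\end{theorem}

The condition in (ii) is necessary.

\begin{theorem}\label{T2}
Suppose that $s<1/2$ and that $\Omega$ is not convex. Impose diffuse reflection, or the in-flow condition $g=M$. For every $0<\eps<1$, there are $\chi\in C_0^\infty(\Omega\times\rr^3;[0,1])$ and a solution with initial datum $M+\eps\chi$ which is discontinuous at a grazing point.
\end{theorem}

For a potential $r^{-k}$ with $k>2$, one has $s=1/k$ and $\gamma=1-4/k$. For all these potentials, continuity up to the boundary is therefore guaranteed exactly when the container is convex.

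At an absorbing wall, that is when $g=0$, we can describe every solution. Such solutions exist by Proposition \ref{exist}.

\begin{theorem}\label{T3}
Let $f$ be a solution with $g=0$, and let $z_0$ be a grazing point. Put $\kappa_0=\kappa(x_0,v_0)$ and $\Phi(r)=f(t_0,x_0,v_0-rN(x_0))$, so that $\Phi(r)=0$ for $r<0$. Then $\Phi(r)\geq cr$ for some $c>0$ and all small $r>0$. Moreover, as $r\to0^+$:

\emph{(i)} if $s>1/2$, or if $\partial\Omega$ is flat near $x_0$, then $\Phi(r)=r^{\frac s{1+s}+o(1)}$;

\emph{(ii)} if $s=1/2$, then $\Phi(r)=r^{\frac{\pi-2\beta}{3\pi+2\beta}+o(1)}$, where $\beta=\arctan(\kappa_0/\lambda)$ and
$$\lambda=\pi K\int f(t_0,x_0,w)\,|v_0-w|^\gamma\,|(v_0-w)\wedge N(x_0)|\,dw;$$

\emph{(iii)} if $s<1/2$, then $\Phi(r)\leq Cr$ when $\kappa_0<0$, and $\liminf\Phi(r)>0$ when $\kappa_0>0$.
\end{theorem}

Thus the estimates of \cite{IS2} fail at the level of first derivatives, in every domain and for every $s$. The exponent $s/(1+s)$ in Theorem \ref{T1} cannot be increased. We do not treat specular or bounce-back reflection, nor the endpoint $\alpha=s/(1+s)$, and the exponent obtained in Theorem \ref{T1}(ii) is not the optimal one.

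The threshold can be read from the scaling $(t,x,v)\mapsto(r^{2s}t,r^{1+2s}x,rv)$ that governs the estimates of \cite{LMP}. Along free trajectories, $\dot d=p$ and $\dot p=\kappa$. In a short time $t$, collisions change $p$ by about $t^{1/2s}$, while the curvature changes it by $\kappa t$. If $s>1/2$, collisions dominate and the wall looks flat. If $s<1/2$, a particle may graze a concave wall without ever having touched it, and it then carries no information about $g$. If $s=1/2$, the two effects have the same size.

The proofs combine barriers with the interior H\"older estimate of \cite{IS1}. We first control $f$ away from $\Sigma_0$. On functions of the normal velocity, the collision operator acts as a one-dimensional fractional Laplacian, to leading order. Its coefficient is a velocity average, hence is continuous at the wall. We solve the resulting model problem with Bessel functions, and powers of its solution give barriers from both sides. This is done in Section \ref{key}. Theorem \ref{T1} is proved in Section \ref{pf1}, and Theorems \ref{T2} and \ref{T3} in Section \ref{pf2}. The appendix contains the comparison principle and the construction of solutions.

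We close with some comments on earlier work. Under angular cutoff, Guo \cite{Guo} proved continuity away from the grazing set in strictly convex domains; see also \cite{GKTT}. Kim \cite{Kim} showed that non-convex walls create discontinuities, which travel into the gas. Theorem \ref{T2} is a non-cutoff counterpart of his result, but here the discontinuity stays on the wall. Without cutoff, the results known to us in general domains concern boundedness \cite{OS}, velocity decay \cite{IL} and existence near equilibrium \cite{Deng}. For second order kinetic Fokker--Planck equations, boundary regularity is well understood \cite{HJV,S2,RW,KW}. The exponent $1/2$ found there at absorbing walls is the value of $s/(1+s)$ at $s=1$. The exponent of our model problem is not new: it is $2s$ times the persistence exponent of an integrated stable process, computed by Profeta and Simon \cite{PS}. We derive it analytically because we need pointwise bounds on the solution. The positivity argument of Section \ref{pf2} is a version of Carleman's spreading mechanism, for which see \cite{IMS}.

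\section{A key barrier at the grazing set}\label{key}

Write $X=\partial_t+v\cdot\nabla_x$ and $m=1+2s$. The change of variables $w=v_*'$, $y=\tan(\theta/2)$ gives Carleman's form of the collision operator \cite{ADVW,S1},
\begin{equation}\label{carl}
\begin{gathered}
Q(F,u)=L_Fu+c_b(F*|\cdot|^\gamma)u,\\
L_Fu(v)=\int_{\rr^3}F(w)|v-w|^\gamma\int_0^\infty\!\!\fint\big(u(v+y|v-w|e)-u(v)\big)\,de\,\frac{k(y)\,dy}{y^{1+2s}}\,dw.
\end{gathered}
\end{equation}
Here $c_b>0$, and the mean is taken over the unit circle orthogonal to $v-w$. The function $k$ lies between two positive constants and tends to $k_0=2^{1-2s}\pi K$ as $y\to0$. Given a solution $f$, we put $\PP=X-L_f$. Then
$$\PP f=S,\qquad 0\leq S:=c_b(f*|\cdot|^\gamma)f\leq C\langle v\rangle.$$
Moreover $L_fu=\int(u(v+h)-u(v))J(z,dh)$, where $J$ is an even measure and
\begin{equation}\label{upper}
\int\min(1,|h|^2/r^2)\,J(z,dh)\leq C\langle v\rangle^2r^{-2s},\qquad r>0.
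\end{equation}

Let $z_0$ be a grazing point. We consider three situations:
\begin{itemize}
\item[(A)] $s\geq1/2$;
\item[(B)] $\partial\Omega$ is flat near $x_0$;
\item[(C)] $\Omega$ is convex. In this situation only, we replace $d(x)$ by $(x-x_0)\cdot N(x_0)\geq0$, and accordingly $p$ by $v\cdot N(x_0)$ and $\kappa$ by $0$.
\end{itemize}
If $s=1/2$ in situation (A), let $\beta$ be as in Theorem \ref{T3}(ii). Otherwise let $\beta=0$. Put
$$\alpha_*=\frac{s\pi-\beta}{(1+s)\pi+\beta},\qquad \rho_\eps=(d+\eps)^{1/m}+|p|.$$
Fix $\zeta\in C_0^\infty(\rr^3;[0,1])$ with $\zeta(v)=1$ for $|v-v_0|\leq1$. The core of the paper is the following construction.

\begin{proposition}\label{barrier}
Let $f$ be as in Theorem \ref{T1}, and assume \emph{(A)}, \emph{(B)} or \emph{(C)}. There is a continuous function $\phi$ on $[0,\infty)\times\rr$, smooth and positive for $d>0$, such that
$$\phi(r^md,rp)=r^{\alpha_*}\phi(d,p)\quad(r>0),\qquad \phi(0,1)=0<\phi(0,-1),$$
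with the following property. Let $0<q<2s/\alpha_*$, $q\neq1$, and $U_\eps=\zeta(v)\phi(d+\eps,p)^q$. There are $c,r_0>0$ such that, for $\eps>0$ and $|z-z_0|+\eps\leq r_0$,
$$\PP U_\eps\geq c\rho_\eps^{q\alpha_*-2s}\ \text{ if }q<1,\qquad \PP U_\eps\leq-c\rho_\eps^{q\alpha_*-2s}\ \text{ if }q>1.$$
For $q<1$, the constants $c$, $r_0$, $\sup\phi/\rho_0^{\alpha_*}$ and a positive lower bound for $\alpha_*$ depend only on $q$ and the quantities listed in Theorem \ref{T1}, provided $t_0\geq\tau_0$ and $|v_0|\leq R$.
\end{proposition}

\subsection{Some preliminary estimates}
A \emph{barrier} is a bounded, locally Lipschitz function $G$ on $[t_1,t_2]\times\overline\Omega\times\rr^3$ such that $D_v^2G$ is locally bounded. The next lemma is proved in Section \ref{traces}.

\begin{lemma}\label{comp}
Let $G$ be a barrier such that $v$ is bounded on $\{f>G\}$. If $f\leq G$ at $t=t_1$ and on $\Sin$, and $\PP G\geq S$ on $\{f>G\}$, then $f\leq G$. The same holds with all inequalities reversed.
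\end{lemma}

Let $Q_r(z_0)=\{0\leq t_0-t<r^{2s},\ |x-x_0-(t-t_0)v_0|<r^m,\ |v-v_0|<r\}$. We use the following interior estimate of Imbert and Silvestre.

\begin{lemma}\label{int}
There are $\alpha_0,C>0$, depending only on the kernel and on \eqref{H}, such that if $r\leq1$ and $Q_r(z_0)\subset(0,T)\times\Omega\times\rr^3$, then
$$\operatorname*{osc}_{Q_{\mu r}(z_0)}f\leq C\langle v_0\rangle^C\mu^{\alpha_0},\qquad0<\mu\leq1.$$
\end{lemma}

For bounded $v_0$, this is the H\"older estimate for weak solutions \cite[Theorem 1.5 and Section 3]{IS1}, whose hypotheses are invariant under the kinetic scaling. For large $v_0$, one first makes the affine change of variables of \cite[Section 5]{IS2}. It makes the ellipticity constants independent of $v_0$, and it distorts the cylinders by a power of $|v_0|$.

The next lemma compares $f$ with its values upstream. Fix $z_0$ with $x_0\in\overline\Omega$, numbers $0<\tau\leq t_0$ and $\ell_0>0$, and a Lipschitz nondecreasing function $\varrho:[0,\tau]\to(0,1]$. With $\xi=t_0-t$ and $\ell(\xi)=\ell_0+2\int_0^\xi\varrho$, define the \emph{tube}
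$$\mathcal T=\{0\leq\xi\leq\tau,\ |v-v_0|\leq\varrho(\xi),\ |x-x_0+\xi v_0|\leq\ell(\xi)\}.$$
Its \emph{bottom} is the slice $\xi=\tau$. The \emph{half tube} is obtained by halving $\varrho$ and $\ell$.

\begin{lemma}\label{tube}
Suppose that $0\leq k_1\leq f\leq k_2$ on the part of the bottom with $x\in\Omega$, and on the part of $\mathcal T$ with $(x,v)\in\Sin$. Then, at the points of the half tube with $x\in\Omega$,
$$k_1(1-I)\leq f\leq k_2+A_0I,\qquad I=C\langle v_0\rangle^2\int_0^\tau\varrho(\xi)^{-2s}d\xi.$$
\end{lemma}

\noindent\textit{Proof of Lemma \ref{tube}.} Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $[0,1/2]$ and $\chi=1$ on $[1,\infty)$. Put $y=x-x_0+\xi v_0$ and
$$Y=\chi\Big(\frac{|v-v_0|}{\varrho(\xi)}\Big)+\chi\Big(\frac{|y|}{\ell(\xi)}\Big)+C\langle v_0\rangle^2\int_\xi^\tau\varrho^{-2s}.$$
Then $Y\geq1$ outside $\mathcal T$, and $Y\leq I$ in the half tube. The first term is nondecreasing in $t$. In $\mathcal T$, where $|y|\geq\ell/2$, we have $X(|y|/\ell)\geq-\varrho/\ell+2\varrho|y|/\ell^2\geq0$. By \eqref{upper}, $\PP Y\geq S/A_0$ in $\mathcal T$ if $C$ is large. Now apply Lemma \ref{comp} to $k_2+A_0Y$ and to $k_1(1-Y)$. \hfill$\Box$

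\subsection{Estimates away from the grazing set}
Let $D_0(z)$ and $D(z)$ be the distances from $(x,v)$ to $\Sigma_0$ and to $\overline{\Sin}$, truncated at $1$. For $x\in\overline\Omega$ near $\partial\Omega$,
\begin{equation}\label{dist}
c|p|/\langle v\rangle\leq D_0\leq d+|p|,\qquad c\,p_-/\langle v\rangle\leq D\leq d+p_-.
\end{equation}

\begin{lemma}\label{away}
Let $f$ be as in Theorem \ref{T1}. For times $t\geq\tau_0$, the function $g$ is H\"older continuous, $f$ takes the values $g$ continuously on $\Sin$, and there are $\alpha,n,C>0$ such that
\begin{equation}\label{e:away}
|f(z)-f(z')|\leq C\big(\langle v\rangle/D_0(z)\big)^n|z-z'|^\alpha.
\end{equation}
Moreover, Theorem \ref{T1}\emph{(i)} holds.
\end{lemma}

\noindent\textit{Proof of Lemma \ref{away}.} Since $\tau_0$ is arbitrary, we may decrease it from one step to the next.

\smallskip
\emph{Step 1: estimate \eqref{e:away} with $D$ in place of $D_0$.} Let $x\in\Omega$ and $\xi_0=cD/\langle v\rangle$, with $c$ small. For $0\leq\xi\leq\xi_0$, the point $(x-\xi v,v)$ is at distance at least $D/2$ from $\overline{\Sin}$. By \eqref{dist}, $d(x-\xi v)$ increases at rate at least $D/4$ whenever it is at most $cD$. Hence
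$$d(x-\xi v)\geq D\xi/4,\qquad0\leq\xi\leq\xi_0.$$
Let $\mu\leq\xi_0^{n_0}$, with $n_0$ large depending on $s$. Put
$$r=\mu^3,\qquad\tau=8r^m/D,\qquad\varrho=\mu r,\qquad\ell_0=\varrho^m/2.$$
Then $\tau+r^{2s}\leq\xi_0$ and $\tau\leq\mu^{2-2s}\varrho^{2s}/4$. The cylinder $Q_r(z'')$ centred at $z''=(t-\tau,x-\tau v,v)$ lies in $(0,T)\times\Omega\times\rr^3$. The tube ending at $z$ with these parameters avoids $\overline{\Sin}$, and its bottom lies in $Q_{2\mu r}(z'')$. By Lemmas \ref{int} and \ref{tube}, the oscillation of $f$ in the half tube is at most $C\langle v\rangle^C(\mu^{\alpha_0}+\mu^{2-2s})$.

The half tube contains every $z'$ with $t'\leq t$ and $|z-z'|\leq\mu^{13}$. Taking $\mu=|z-z'|^{1/13}$, and exchanging $z$ and $z'$ if necessary, we obtain
\begin{equation}\label{step1}
|f(z)-f(z')|\leq C(\langle v\rangle/D(z))^{n_1}|z-z'|^{\alpha_1},\qquad\alpha_1\leq1\leq n_1,
\end{equation}
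for $|z-z'|\leq\xi_0^{13n_0}$. For larger $|z-z'|$, this follows from $f\leq A_0$ after increasing $n_1$. In particular, $f$ is continuous up to the outgoing boundary.

\smallskip
\emph{Step 2: diffuse reflection.} Compare the fluxes $\int fp_-\,dv$ at two boundary points $(t,x)$ and $(t',x')$ at a small distance $\eps$. For a small $\delta>0$, split the velocities into
\begin{equation}\label{split}
\{|v|>\eps^{-\delta}\},\qquad\{|v|\leq\eps^{-\delta},\ |p|\leq\eps^{10\delta}\},\qquad\text{and the rest}.
\end{equation}
The first region contributes $O(\eps^\delta)$ by the energy bound and Fatou's lemma. The second contributes $O(\eps^\delta)$ because $f\leq A_0$. The third contributes $O(\eps^{\alpha_1-C\delta})$ by \eqref{dist} and \eqref{step1}. So, for both boundary conditions, $g$ is bounded and H\"older continuous, with some exponent $\alpha_2\leq1$.

\smallskip
\emph{Step 3: the incoming boundary.} Suppose that $p>0$ and $d(x)\leq\eps\leq(c\min(p,1)/\langle v\rangle)^8$. Use the tube ending at $z$ with $\tau=\eps^{1/2}$, $\varrho=\eps^{1/8}$ and $\ell_0=\eps$. On its bottom,
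$$d\leq2\eps-p\tau+C|v|^2\tau^2+2\varrho\tau<0.$$
Only the boundary data enter Lemma \ref{tube}. If $\bar x$ is the projection of $x$ on $\partial\Omega$, we get
\begin{equation}\label{step3}
|f(z)-g(t,\bar x,v)|\leq C\langle v\rangle^2\eps^{\alpha_2/8}.
\end{equation}

\smallskip
\emph{Step 4: conclusion.} Let $\eps=|z-z'|^{\alpha_1/2n_1}$. We may assume $\eps\leq(cD_0(z)/\langle v\rangle)^8$, since \eqref{e:away} is otherwise trivial. If $D(z)\geq\eps$, we use \eqref{step1}. If $D(z)<\eps$, then \eqref{dist} shows that $d\leq2\eps$ and $p\geq D_0(z)/4$ at both $z$ and $z'$, and we use \eqref{step3} at both points. This proves \eqref{e:away}. The statement in $L^1(\langle v\rangle^adv)$ follows from \eqref{e:away} by the splitting \eqref{split}; the second region is not needed when $x$ is far from $\partial\Omega$. \hfill$\Box$

\subsection{A one-dimensional model}
Let $\lambda>0$ and $|\beta|<\pi/2$, with $\beta=0$ unless $s=1/2$. Let $|D_p|^{2s}$ be the multiplier with symbol $|\eta|^{2s}$. On the half-plane $d>0$, consider
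$$\PP_0=p\,\partial_d+\lambda\tan\beta\,\partial_p+\lambda|D_p|^{2s},\qquad\rho=d^{1/m}+|p|.$$

\begin{lemma}\label{model}
There is a function $\phi$, with the regularity, sign, homogeneity and boundary values stated in Proposition \ref{barrier}, such that $\PP_0\phi=0$ for $d>0$ and
\begin{equation}\label{phib}
|\partial_p^j\phi|\leq C\rho^{\alpha_*-j},\qquad j=0,1,2.
\end{equation}
It depends continuously on $(\lambda,\beta)$, and $C$ is locally uniform in these parameters.
\end{lemma}

\noindent\textit{Proof of Lemma \ref{model}.} Put $\mathbf c=\lambda(1+i\tan\beta)$ and $\psi=\arg(i\mathbf c)=\frac\pi2+\beta\in(0,\pi)$. For $0<\alpha<\min(1,2s)$, let $\nu=(1+\alpha)/m\in(0,1)$ and
$$\mathcal K(w)=2w^{\nu/2}K_\nu(2\sqrt w),$$
where $K_\nu$ is the modified Bessel function. The function $\mathcal K$ is holomorphic for $|\arg w|<\pi$. In closed subsectors, it is $O(e^{-c|w|^{1/2}})$ at infinity, together with its derivatives. It satisfies
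$$w\mathcal K''+(1-\nu)\mathcal K'=\mathcal K,\qquad\mathcal K(w)=\Gamma(\nu)+\Gamma(-\nu)w^\nu+O(w)\quad(w\to0),$$
and the expansion may be differentiated. Define $B(d,\eta)=\eta^{-1-\alpha}\mathcal K(i\mathbf c\,d\,\eta^m/m)$ and
$$\phi_\alpha(d,p)={\rm Re}\Big(e^{-i\nu\psi}\int_0^\infty\big(\Gamma(\nu)\eta^{-1-\alpha}-e^{ip\eta}B(d,\eta)\big)\,d\eta\Big).$$
This function is continuous in all variables and parameters, and smooth for $d>0$. It satisfies $\phi_\alpha(r^md,rp)=r^\alpha\phi_\alpha(d,p)$.

Let $d>0$. The properties of $\mathcal K$ give
$$\partial_\eta\partial_dB=i\mathbf c\,\eta^{2s}B,\qquad\partial_dB(d,0^+)=\nu\Gamma(-\nu)(i\mathbf c/m)^\nu d^{\nu-1}.$$
The last two terms of $\PP_0$ multiply $e^{ip\eta}$ by $\mathbf c\,\eta^{2s}$, and $\eta^{2s}B$ is integrable because $\alpha<2s$. For the first term we write $pe^{ip\eta}=-i\partial_\eta e^{ip\eta}$ and integrate by parts. The integrals cancel, and
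$$\PP_0\phi_\alpha=-{\rm Re}\big(ie^{-i\nu\psi}\partial_dB(d,0^+)\big)=0,$$
since $e^{-i\nu\psi}(i\mathbf c)^\nu$ is real.

By homogeneity, it suffices to bound $\partial_p^j\phi_\alpha$ on $\{\rho=1\}$. Where $d$ is bounded below, the bound follows from the decay of $\mathcal K$. Where $|p|$ is bounded below, we turn the ray of integration in the formula for $\partial_p^j\phi_\alpha$, $j=1,2$, by a small angle with the sign of $p$. Then $e^{ip\eta}$ decays exponentially and $\mathcal K$ stays bounded. Thus $|\partial_p^j\phi_\alpha|\leq C\rho^{\alpha-j}$. The same argument, applied to the part $\eta\geq1$ of the integral, shows that
\begin{equation}\label{small}
\phi_\alpha=\alpha^{-1}\Gamma(\nu)\cos(\nu\psi)+O(1)\quad\text{on }\{\rho=1\},\quad\text{as }\alpha\to0.
\end{equation}

At $d=0$, the identity $\int_0^\infty(1-e^{ip\eta})\eta^{-1-\alpha}d\eta=|\Gamma(-\alpha)|(-ip)^\alpha$ gives
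$$\phi_\alpha(0,\pm1)=\Gamma(\nu)|\Gamma(-\alpha)|\cos\Big(\nu\psi\pm\frac{\pi\alpha}2\Big).$$
The angle $\nu\psi+\pi\alpha/2$ increases with $\alpha$, from the value $\psi/m<\pi/2$. It equals $\pi/2$ exactly at $\alpha=\alpha_*$, and $0<\alpha_*<\min(1,2s)$. Both boundary values are therefore positive for $\alpha<\alpha_*$, and $\phi_{\alpha_*}(0,1)=0<\phi_{\alpha_*}(0,-1)$.

It remains to prove positivity. Suppose that $\alpha\leq\alpha_*$, that $\phi_\alpha\geq0$, and that $\phi_\alpha$ vanishes at a point with $d>0$. Its gradient vanishes there, so the equation forces $\phi_\alpha(d,\cdot)\equiv0$. This is impossible, since $|p|^{-\alpha}\phi_\alpha(d,p)\to\phi_\alpha(0,-1)>0$ as $p\to-\infty$. Hence the set of $\alpha\in(0,\alpha_*)$ such that $\phi_\alpha>0$ on $\{\rho=1\}$ is closed. It is open, and it is nonempty by \eqref{small}. So it is all of $(0,\alpha_*)$. It follows that $\phi=\phi_{\alpha_*}$ is nonnegative, hence positive for $d>0$. \hfill$\Box$

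\subsection{From the model to the Boltzmann operator}
\noindent\textit{Proof of Proposition \ref{barrier}.} Let $z$ be near $z_0$, so that $N=\nabla d(x)$ is a unit vector. In \eqref{carl}, a jump changes $p$ by $y|(v-w)\wedge N|\cos\varphi$, where $\varphi$ is uniform on the circle. For a function of $p$ alone we thus have
$$L_fu=\int_\rr\big(u(p+h)-u(p)\big)\frac{a(z,h)\,dh}{|h|^{1+2s}},$$
in the principal value sense, with
$$a(z,h)=\frac12\int f(t,x,w)|v-w|^\gamma\fint j^{2s}k(|h|/j)\,d\varphi\,dw,\qquad j=|(v-w)\wedge N|\,|\cos\varphi|.$$
By \eqref{H}, $a$ lies between two positive constants. The weight in this integral is $O(\langle w\rangle^{\gamma+2s})$, and $\gamma+2s<2$. So Theorem \ref{T1}(i) and \eqref{H} show that, as $(z,h)\to(z_0,0)$,
$$a(z,h)\to a_0=\frac{k_0}2\fint|\cos\varphi|^{2s}d\varphi\int f(t_0,x_0,w)|v_0-w|^\gamma|(v_0-w)\wedge N(x_0)|^{2s}dw.$$
The rate is uniform in the sense of the proposition. Set $\lambda=a_0\int_\rr(1-\cos h)|h|^{-1-2s}dh$. For $s=1/2$, this is the number in Theorem \ref{T3}(ii). The pair $(\lambda,\beta)$ stays in a compact subset of the admissible range. Let $\phi$ be given by Lemma \ref{model}.

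We abbreviate $\phi=\phi(d+\eps,p)$, $\phi_h=\phi(d+\eps,p+h)$ and $\rho=\rho_\eps$. Since $Xd=p$ and $Xp=\kappa$,
$$\PP\phi=(\kappa-\lambda\tan\beta)\partial_p\phi-\frac12\int(\phi_h+\phi_{-h}-2\phi)\frac{a(z,h)-a_0}{|h|^{1+2s}}dh.$$
We claim that
\begin{equation}\label{err}
\PP\phi=o(1)\rho^{\alpha_*-2s}\qquad\text{as }|z-z_0|+\eps\to0.
\end{equation}
The first term vanishes in situations (B) and (C). In situation (A), it is $O(\rho^{\alpha_*-1})$ if $s>1/2$, and $O(|\kappa-\kappa_0|\rho^{\alpha_*-1})$ if $s=1/2$. For the second term, \eqref{phib} gives
$$|\phi_h+\phi_{-h}-2\phi|\leq C\rho^{\alpha_*}\min\big(|h/\rho|^2,|h/\rho|^{\alpha_*}\big).$$
We substitute $h=\rho h'$ and use dominated convergence. This proves \eqref{err}.

Next,
$$\PP(\phi^q)=q\phi^{q-1}\PP\phi+\int\mathcal B(\phi,\phi_h)\frac{a(z,h)\,dh}{|h|^{1+2s}},\qquad\mathcal B(y,y')=y^q+qy^{q-1}(y'-y)-y'^q.$$
Since $\phi(0,-1)>0$, homogeneity provides a constant $C_0$ such that
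$$\phi_h\geq\max(2\phi,c\rho^{\alpha_*})\qquad\text{for }-2C_0\rho\leq h\leq-C_0\rho.$$
If $q<1$, then $\mathcal B\geq0$, and $\mathcal B(y,y')\geq cy^{q-1}y'$ for $y'\geq2y$. Hence
$$\PP(\phi^q)\geq(c-o(1))\phi^{q-1}\rho^{\alpha_*-2s}\geq c'\rho^{q\alpha_*-2s},$$
because $\phi\leq C\rho^{\alpha_*}$. If $q>1$, then $\mathcal B\leq0$, and $\mathcal B(y,y')\leq-cy'^q$ for $y'\geq2y$. Hence $\PP(\phi^q)\leq-(c-o(1))\rho^{q\alpha_*-2s}$.

Finally, since $q\alpha_*<2s$, multiplication by $\zeta$ changes $\PP(\phi^q)$ near $z_0$ by a bounded term. This term is negligible when $\rho$ is small. \hfill$\Box$

\section{Proof of Theorem \ref{T1}}\label{pf1}

Part (i) is contained in Lemma \ref{away}. Let $z_0$ be a grazing point with $t_0\geq\tau_0$ and $|v_0|\leq R$, in one of the situations (A), (B), (C). Put
\begin{equation}\label{omega}
\omega(z)=|t-t_0|+|x-x_0|^2+\frac{|v-v_0|^2}{1+|v-v_0|^2}.
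\end{equation}
By \eqref{upper}, $\PP\omega$ is bounded near $z_0$. We work in the time interval $|t-t_0|\leq\tau_0/2$, as all the estimates are trivial outside it.

\begin{lemma}\label{graz}
Let $0<q<1$, $\eta\geq0$ and $\Lambda\geq1$. Let $G_0$ be a barrier such that $|G_0|\leq C$, and $|\PP G_0|\leq C$ near $z_0$. If $|f-G_0|\leq\eta+\Lambda\omega$ on $\Sin$, then
$$|f-G_0|\leq\eta+C'\Lambda\big(\rho_0^{q\alpha_*}+\omega\big).$$
\end{lemma}

\noindent\textit{Proof of Lemma \ref{graz}.} Let $G=G_0+\eta+C_1\Lambda(U_\eps+\omega)$, with $C_1\geq1$. Then $f\leq G$ on $\Sin$. On $\{f>G\}$ we have $\omega\leq(A_0+C)/C_1$. For $C_1$ large, this set lies in a small neighbourhood of $z_0$, and in particular avoids the time $t_0-\tau_0/2$. For small $\eps$, Proposition \ref{barrier} gives $\PP(U_\eps+\omega)\geq1$ there. Hence $\PP G\geq C_1-C\geq S$. Apply Lemma \ref{comp} and let $\eps\to0$. The lower bound is proved in the same way. \hfill$\Box$

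\medskip
To prove (ii), we use situation (A) or (C). The function $g$ is bounded and H\"older continuous of exponent $\alpha_2$. So, for $0<\eta<1$,
$$|g-g(z_0)|\leq\eta+C\eta^{-2/\alpha_2}\omega\quad\text{on }\Sin.$$
Apply Lemma \ref{graz} with $G_0=g(z_0)$ and $q=1/2$, and choose for $\eta$ a small power of $|z-z_0|$. Since $\rho_0\leq C|z-z_0|^{1/m}$ near $z_0$, we find $\alpha_3>0$ such that
\begin{equation}\label{pt}
|f(z)-g(z_0)|\leq C|z-z_0|^{\alpha_3}.
\end{equation}
Now let $z,z'$ be two close points with velocities in $B_R$. Put $\eps=|z-z'|^{\alpha/2n}$, where $\alpha\leq1\leq n$ are as in \eqref{e:away}. If $D_0(z)\geq\eps$, we use \eqref{e:away}. Otherwise both points lie within $2\eps$ of a grazing point, and we use \eqref{pt} twice. This proves (ii).

To prove (iii), we use (A) if $s>1/2$, and (C) otherwise. Then $\alpha_*=s/(1+s)$. Let $\delta$ be the quantity in parentheses in (iii), and assume $\delta\leq1$. In situation (C), $\rho_0\leq C\delta$ because $v_0\cdot N(x_0)=0$. In situation (A), Taylor's formula gives
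$$d\leq C(\delta^m+\delta^{4s})\leq C\delta^m,\qquad|p|\leq C(\delta+\delta^{2s})\leq C\delta,$$
so again $\rho_0\leq C\delta$. Also $\omega+|g(z)-g(z_0)|\leq C\delta^{\min(1,2s)}$. Lemma \ref{graz}, with $G_0=g$, $\eta=0$, $\Lambda=1$ and $q$ close to $1$, completes the proof. \hfill$\Box$

\section{Proofs of Theorems \ref{T2} and \ref{T3}}\label{pf2}

\subsection{Concave walls}
Write $N_0=N(x_0)$.

\begin{lemma}\label{concave}
Let $s<1/2$, and let $(x_0,v_0)\in\Sigma_0$ satisfy $\kappa_0=\kappa(x_0,v_0)>0$. There is $\eps_0>0$ such that, for small $\tau$, the set
$$K_\tau=\{|x-x_0+\tau v_0|\leq2\eps_0\tau^2,\ |v-v_0|\leq2\eps_0\tau\}$$
is a compact subset of $\Omega\times\rr^3$. If $\tau\leq t_0<T$ and $0\leq k_1\leq f(t_0-\tau,\cdot)\leq k_2$ on $K_\tau$, then, for all small $r>0$,
$$k_1(1-C\tau^{1-2s})\leq f(t_0,x_0,v_0-rN_0)\leq k_2+C\tau^{1-2s}.$$
\end{lemma}

\noindent\textit{Proof of Lemma \ref{concave}.} The first claim follows from $d(x_0-\tau v_0)=\kappa_0\tau^2/2+O(\tau^3)$. Consider the tube ending at $(t_0,x_0,v_0-rN_0)$ with $\varrho(\xi)=\eps_0(r+\xi)$ and $\ell_0=r^2$. In this tube,
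$$p=-r-\kappa_0\xi+O\big(\eps_0(r+\xi)\big)+O\big((r+\xi)^2\big).$$
This is negative if $\eps_0$, $\tau$ and $r$ are small, so the tube avoids $\Sin$. For small $r$, its bottom lies in $\{t_0-\tau\}\times K_\tau$. Since $s<1/2$, we have $\int_0^\tau\varrho^{-2s}\leq C\tau^{1-2s}$ uniformly in $r$. We conclude by Lemma \ref{t\string ube} and the continuity of $f$ at outgoing points. \hfill$\Box$

\medskip
\noindent\textit{Proof of Theorem \ref{T2}.} Choose $(x_0,v_0)\in\Sigma_0$ with $|v_0|=1$ and $\kappa_0>0$. Then $\kappa(x_0,-v_0)>0$ as well. For small $\tau$, take $\chi$ equal to $1$ on $K_\tau$ and supported in $\Omega\times B_{1/2}(v_0)$. Proposition \ref{exist} gives a solution with datum $M+\eps\chi$. Its lifetime and its constants in \eqref{H} do not depend on $\tau$. Apply Lemma \ref{concave} with $t_0=\tau$, at $v_0$ and at $-v_0$. As $\tau\to0$,
\begin{align*}
\liminf_{r\to0^+}f(\tau,x_0,v_0-rN_0)&\geq M(v_0)+\eps-o(1),\\
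\limsup_{r\to0^+}f(\tau,x_0,-v_0-rN_0)&\leq M(v_0)+o(1).
\end{align*}
On the incoming side, $f(\tau,x_0,\cdot)$ is a constant multiple of $M$, so it has the same limit at $v_0$ and at $-v_0$. For small $\tau$, $f$ is therefore discontinuous at one of the points $(\tau,x_0,\pm v_0)$. \hfill$\Box$

\subsection{Absorbing walls}
From now on $g=0$. For $0<t_0<T$ and $x_0\in\overline\Omega$, let
$$H=\{v:(x_0,v)\notin\overline{\Sin}\},\qquad O=\{v\in H:f(t_0,x_0,v)>0\}.$$
The set $H$ is $\rr^3$ or an open half-space. The set $O$ is open, and it is nonempty by Theorem \ref{T1}(i) and the lower bound on the mass. We say that $z_0=(t_0,x_0,v_0)$ is \emph{fed} if there are $v_1,w_1\in O\setminus\{v_0\}$ with $(v_1-v_0)\cdot(w_1-v_0)=0$.

\begin{lemma}\label{hopf}
If $z_0$ is fed, there are a neighbourhood $V$ of $z_0$ and $c>0$ with the following property. Let $W$ be a barrier such that $W\leq0$ outside $V$ and on $\Sin$, and $\PP W\leq C_2$ on $\{W>0\}$, where $C_2>0$. Then $f\geq cW/C_2$.
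\end{lemma}

\noindent\textit{Proof of Lemma \ref{hopf}.} Choose a smooth function $\chi$ with $0\leq\chi\leq f$, positive at $(t_0,x_0,v_1)$ and supported close to this point. In a small neighbourhood $V$ of $z_0$, we have $\chi=0$. We also have $L_f\chi\geq c>0$ there, by \eqref{carl} and the positivity of $f$ near $(t_0,x_0,w_1)$. Let $G=\chi+cW/C_2$. The set $\{f<G\}$ is contained in $\{W>0\}\subset V$, where $\PP G\leq0\leq S$. Apply Lemma \ref{comp}, starting from a time before $V$. \hfill$\Box$

\begin{lemma}\label{pos}
We have $O=H$, and every grazing point is fed.
\end{lemma}

\noindent\textit{Proof of Lemma \ref{pos}.} If $z_0$ is fed and $v_0\in H$, then $v_0\in O$. Indeed, it suffices to take $W=\eps-\omega$ in Lemma \ref{hopf}, with $\eps$ small and $\omega$ as in \eqref{omega}.

The set $O$ contains an open disc, of centre $u$ and radius $r$, in a plane $\Pi\subset H$. Let $e$ be a unit normal to $\Pi$. Write $v_0=u+y+he$ with $y\perp e$, and assume $|y|^2/2+h^2<r^2$. The sphere through $v_0$ with centre $u+y/2$ has a diameter in $\Pi$ orthogonal to $y$. Its endpoints are at squared distance $|y|^2/2+h^2$ from $u$, so they lie in the disc. Thus $v_0\in O$, or $z_0$ is fed.

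Taking $h=0$, we see that $O$ contains the concentric disc of radius $\sqrt2\,r$. By iteration, $\Pi\subset O$. We may then take $r$ arbitrarily large, and both claims follow. \hfill$\Box$

\medskip
\noindent\textit{Proof of Theorem \ref{T3}.} Let $z_0$ be a grazing point. At $(t_0,x_0,v_0-rN_0)$ we have $d=0$, $p=-r$ and $\omega\leq r^2$. For large $\Lambda$, the function $W=-\zeta p-\Lambda\omega$ satisfies the hypotheses of Lemma \ref{hopf}. Hence $\Phi(r)\geq cr$ for small $r>0$.

In cases (i) and (ii), we use situation (A) or (B), and $\alpha_*$ is the stated exponent. Lemma \ref{graz} with $G_0=0$ gives $\Phi(r)\leq C_qr^{q\alpha_*}$ for every $q<1$. For $q>1$ close to $1$, put
$$W=U_\eps-\sup_{\Sin}U_\eps-\Lambda\omega.$$
The supremum tends to $0$ with $\eps$, because $\phi(0,p)=0$ for $p\geq0$. Fix $\Lambda$ so large that $\{W>0\}$ lies in $V$ and in the region where Proposition \ref{barrier} applies. On this set, $\PP W\leq C\Lambda$ uniformly in small $\eps$. Lemma \ref{hopf}, followed by the limit $\eps\to0$, gives
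$$\Phi(r)\geq c_q\big(\phi(0,-1)^qr^{q\alpha_*}-\Lambda r^2\big).$$
Letting $q\to1$ from both sides proves (i) and (ii).

Now let $s<1/2$. If $\kappa_0>0$, fix $\tau$ so that $C\tau^{1-2s}\leq1/2$ in Lemma \ref{concave}. By Lemma \ref{pos} and continuity, $f(t_0-\tau,\cdot)$ has a positive minimum on $K_\tau$. Hence $\liminf\Phi(r)>0$.

If $\kappa_0<0$, put $Z=(p^2+2|\kappa_0|(d+\eps))^{1/2}-p\geq0$. Then $|\partial_pZ|\leq2$, and
$$XZ=-\kappa+(\kappa-\kappa_0)\frac p{Z+p}\longrightarrow|\kappa_0|\qquad\text{as }z\to z_0,$$
uniformly in $\eps>0$. Let $\Theta:[0,\infty)\to[0,2]$ be smooth, with $0\leq\Theta'\leq1$ and $\Theta(y)=y$ for $y\leq1$. Put $Z_\mu=\mu\Theta(Z/\mu)$. Since $s<1/2$, \eqref{upper} gives $|L_fZ_\mu|\leq C\mu^{1-2s}$ near $z_0$. So we can fix $\mu$ small such that $\PP(Z_\mu+\mu\omega)\geq|\kappa_0|/2$ at all points near $z_0$ where $Z<\mu$. For $C_3$ large, $G=C_3(Z_\mu+\mu\omega)$ is smaller than $f$ only at such points, and $\PP G\geq S$ there. Lemma \ref{comp} gives $f\leq G$. Letting $\eps\to0$, we obtain $\Phi(r)\leq C_3(2r+\mu r^2)$. \hfill$\Box$

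\section{Appendix}

\subsection{Traces and the comparison principle}\label{traces}
Under \eqref{H}, the operator $L_f$ maps $L^\infty\cap H^s_{\rm loc}$ into $H^{-s}_{\rm loc}$, with bounds uniform in $(t,x)$; see \cite[Sections 3--5]{IS1}. So a solution satisfies $Xf\in L^2_{t,x}H^{-s}_{v,\rm loc}$.

We recall the standard trace argument (compare \cite{S2,OS}). Let $u$ be bounded and compactly supported in $v$, with $u\in L^2_{t,x}H^s_v$ and $Xu\in L^2_{t,x}H^{-s}_v$. After a partition of unity in $(t,x)$, we translate inwards and mollify in $(t,x)$. These two operations commute with $X$. We then mollify in $v$ at a much finer scale. This produces uniformly bounded smooth functions $u_n$, with $u_n\to u$ in $L^2H^s$ and $Xu_n\to Xu$ in $L^2H^{-s}$.

Green's formula for $(u_n-u_{n'})^2p$, with a cutoff in time, shows that the boundary values converge locally in $L^2(p^2)$. Since they are bounded, they converge in $L^2(|p|)$. Green's formula for $(u_n-u_{n'})^2$ then gives convergence in $C_tL^2_{x,v}$. This defines the traces. Since $(u_n)_+\rightharpoonup u_+$ in $L^2H^s$, we obtain
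\begin{equation}\label{green}
\Big[\frac12\int u_+^2\,dx\,dv\Big]_{t_1}^{t}=\int_{t_1}^t\!\int_\Omega\langle Xu,u_+\rangle+\frac12\int_{t_1}^t\!\int_{\partial\Omega\times\rr^3}u_+^2\,p.
\end{equation}

\noindent\textit{Proof of Lemma \ref{comp}.} Let $u=f-G$. Since $u_+$ has bounded support in $v$, formula \eqref{green} applies, by means of a cutoff equal to $1$ near this support. The boundary term is nonpositive, and
$$\langle Xu,u_+\rangle=\langle L_fu,u_+\rangle+\int(S-\PP G)u_+\,dv\leq\langle L_fu,u_+\rangle.$$
For smooth $u$, convexity gives $2u_+L_fu\leq L_f(u_+^2)$. Since $\int Q(f,u_+^2)\,dv=0$, \eqref{carl} yields
$$2\langle L_fu,u_+\rangle\leq-c_b\int(f*|\cdot|^\gamma)u_+^2\,dv\leq0.$$
This inequality extends to our $u$ by mollification. Hence $u_+=0$. For the reversed statement, take $u=G-f$. \hfill$\Box$

\subsection{Existence of solutions}

\begin{proposition}\label{exist}
Let $A_1\geq1$, and let $\chi_0\in C_0^\infty(B_{1/2})$ be nonnegative and nonzero. Let $f_0$ be continuous, with
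$$\chi_0(v+N(x))\leq f_0(x,v)\leq A_1e^{-|v|^2/2}.$$
For $g=0$, for $g=M$, and for diffuse reflection, there is a solution with initial datum $f_0$. Its lifetime $T$ and the constants in \eqref{H} depend only on $A_1$, $\chi_0$, $\Omega$ and the kernel.
\end{proposition}

\noindent\textit{Proof of Proposition \ref{exist}.} Let $Q_n$ be the collision operator restricted to $\theta>1/n$. For $0\leq t\leq1/(4\Lambda)$, put
$$E=\exp\big(\Lambda t\langle v\rangle^2-|v|^2/2\big),\qquad G=A_1\Theta(p)E.$$
Here $\Theta$ is smooth and nondecreasing, with $\Theta=1$ for $p\leq-1/C_4$ and $\Theta=C_4$ for $p\geq0$. The outgoing flux of $\Theta E$ is at most $C(1+1/C_4)$, with an absolute constant $C$. Fix $C_4$ so large that, on $\Sin$, $G$ dominates its own diffuse reflection. Clearly $XG\geq(\Lambda-C)\langle v\rangle^2G$.

We claim that, uniformly in $n$ and $\Lambda$,
\begin{equation}\label{gauss}
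Q_n(F,G)\leq C\langle v\rangle^{\gamma+2s}G\qquad\text{whenever }0\leq F\leq G.
\end{equation}
For the angles $\theta\geq\theta_1/\langle v\rangle$, we drop the loss term and use $E(v')E(v_*')=E(v)E(v_*)$. The integral of $b$ over these angles is $O(\langle v\rangle^{2s})$, which gives the required bound.

For the remaining angles we use \eqref{carl}. The jump $h=y|v-w|e$ satisfies $h\cdot v=h\cdot w$ and $|h|\leq C\theta\langle v\rangle\langle w\rangle\leq C\theta_1\langle w\rangle$. If $\theta_1$ is small, Taylor's formula gives
$$\fint G(v+h)\,de-G(v)\leq CG(v)|h|^2\langle w\rangle^2e^{|h||w|}\leq CG(v)\theta^2\langle v\rangle^2\langle w\rangle^4e^{|w|^2/8}.$$
Since $F(w)\leq Ce^{-|w|^2/4}$, integration in $w$ and $\theta$ proves \eqref{gauss}. We now fix $\Lambda$ so that $XG\geq Q_n(F,G)$ for all such $F$.

Set $f_n=f_0$ for $t\leq0$. On successive intervals of length $1/n$, solve the linear problem
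$$Xf_n=Q_n(F_n,f_n),\qquad F_n(t)=f_n(t-1/n).$$
For diffuse reflection, the flux is delayed in the same way. Each linear problem is solved by integrating along characteristics and iterating the gain term, starting from $0$. Since $G$ increases with $t$, the iterates increase and stay below $G$. Thus $0\leq f_n\leq G$.

The proof of Lemma \ref{comp} applies to $f_n$. We use it with the lower barrier $\chi_0(v+N(x))-Ct$, which is nonpositive on $\Sin$. This bounds the mass density from below on an interval $(0,T)$ independent of $n$. The energy identity and the cancellation lemma \cite{ADVW} give
\begin{equation}\label{diss}
\int_{\theta>1/n}|v-v_*|^\gamma b\,F_n(v_*)\big(f_n(v')-f_n(v)\big)^2\,d\sigma\,dv_*\,dv\,dx\,dt\leq C.
\end{equation}

Along a subsequence, $f_n$ and $F_n$ converge weakly-$*$ to the same limit $f$, which satisfies \eqref{H}. The weak form of $Q_n$ shows that $Xf_n$ is bounded in $L^2_{t,x}H^{-4}_{v,\rm loc}$. By the averaging lemma \cite{DLM}, the velocity averages of $f_n$ and $F_n$ converge strongly. Hence $F_n(v_*)f_n(v)\rightharpoonup f(v_*)f(v)$, and $f$ solves \eqref{bol}.

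To pass to the limit in \eqref{diss}, we bound the square from below by $2(f_n(v')-f_n(v))\Psi-\Psi^2$, where $\Psi$ is a test function supported away from $\theta=0$. We then let $n\to\infty$ and take the supremum over $\Psi$. So \eqref{diss} holds for $f$, with all angles. By the coercivity estimate of \cite{ADVW}, under \eqref{H} this integral, together with the $L^2$ norm, controls the norm of $f$ in $L^2_{t,x}H^s(B_R)$.

Finally, Green's formula with smooth test functions shows that the traces of $f_n$ converge weakly to those of $f$. The initial and boundary conditions are affine, so they pass to the limit. \hfill$\Box$

\end{document}
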